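# Sharp exit times through a chaotic edge state, and generic failure of the Eyring–Kramers law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study, as $h\to0$, the mean time that the process $dX_t=b(X_t)dt+\sqrt h\,dB_t$ needs to escape from a stable equilibrium. The cheapest way out of the basin is assumed to pass through a hyperbolic invariant set. This set may be chaotic and the basin boundary may be fractal. Under a non-degeneracy condition on the optimal paths, we prove a sharp formula with relative error $O(h|\ln h|)$. For a chaotic saddle in dimension three with one optimal path, the prefactor is a non-constant periodic function of $\ln h$. In dimension four it can contain any power $h^{-\kappa}$ with $\kappa>1/2$. Finally, we construct an open set of drifts in which the generic drift has no prefactor exponent at all.

## 1. Introduction and main results

### 1.1. Setting and assumptions

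Let $b$ be a smooth, compactly supported vector field on $\mathbf R^d$, with flow $\varphi_t$, and consider
$$dX_t=b(X_t)\,dt+\sqrt h\,dB_t .$$
Let $\Omega$ be a smooth bounded domain with outer normal $n$, and let $\tau$ be the exit time from $\Omega$. The Freidlin–Wentzell cost is
$$V(x,y)=\inf\frac12\int|\dot\phi-b(\phi)|^2dt=\inf\int\big(|b(\phi)||\dot\phi|-b(\phi)\cdot\dot\phi\big)dt, \tag{1.1}$$
where $\phi$ runs over the paths from $x$ to $y$ in $\overline\Omega$, of any duration. It is a Lipschitz function. Two points are *equivalent* if $V(x,y)=V(y,x)=0$. The cost of leaving is $U(x)=\min_{z\in\partial\Omega}V(x,z)$.

**[A$_{x_0}$]** There is a point $x_0\in\Omega$ with $b(x_0)=0$ such that the spectrum of $Db(x_0)$ lies in $\{\operatorname{Re}<0\}$.

We write $V(x)=V(x_0,x)$ and $V_*=U(x_0)$. Let $\mathscr B$ be the set of points whose forward orbit stays in $\Omega$ and tends to $x_0$. Let $\mathscr E$ be the set of points of $\overline\Omega$ whose forward orbit leaves $\overline\Omega$. Both sets are open in $\overline\Omega$. One has $U>0$ on $\mathscr B$ and $U=0$ on $\mathscr E$.

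**[A$_{\rm FW}$]** There are finitely many equivalence classes $K_0=\{x_0\},K_1,\dots,K_m\subset\Omega$ such that the limit set of every half-orbit contained in $\overline\Omega$ lies in one of them. For each $i$, either $V(K_i,x_0)=0$ or $U(K_i)=0$.

**[A$_\Lambda$]** The class $\Lambda=K_1$ is a hyperbolic basic set on which $b\ne0$, and one of its local unstable manifolds meets $\mathscr E$. Moreover $V(\Lambda)<V(K_i)$ for $i\ge2$, and $b\cdot n>0$ on $\partial\Omega\cap\{V\le V(\Lambda)\}$.

The second assumption is the usual finiteness condition of [FW, Chapter 6], together with the absence of a second trap. The third says that the process leaves the basin through $\Lambda$, called the *edge state*, and then flows out of $\Omega$. Transitions to another attractor fit this setting: one removes from $\Omega$ a trapping neighborhood of that attractor.

A basic set is compact, locally maximal and transitive, with a splitting $E^u\oplus\mathbf Rb\oplus E^s$. We put $k=\dim E^u$. The strong unstable manifold of $y$, of small radius $r$, is $W^u_r(y)$. The weak manifolds are $W^{cu}$ and $W^{cs}$. Standard facts on hyperbolic sets are taken from [FH]. The letters $c,C$ denote positive constants independent of $h$.

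### 1.2. Purpose of this work

Le Peutrec, Michel and Nectoux [LMN] found the sharp equivalent of $\mathbf E[\tau]$ for non-Gibbsian drifts $b=-(\nabla f+\ell)$, with $\ell\cdot\nabla f=0$, when $\overline\Omega$ lies inside the basin. They left open the passage through a saddle. Nectoux [N] has since treated a saddle point, proving the formula of Bouchet and Reygner [BR1]. In these results the answer has the Eyring–Kramers form
$$\mathbf E[\tau]\sim C\,h^{-\kappa}e^{V_*/h}. \tag{1.2}$$
In both works $f$ is a strict Lyapunov function, so the only recurrent points are equilibria. For a general drift the edge state can be chaotic, as it is in shear flows [SEY] and in climate models [LB].

We address two questions. What replaces (1.2) when the edge state is chaotic? Does some version of (1.2) at least hold for generic drifts? Theorem 1 answers the first for hyperbolic edge states. Theorem 4 answers the second in the negative.

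The difficulty is that infinitely many families of almost optimal paths compete. We therefore build the quasi-mode on the Lagrangian manifold that carries all these paths. Its almost optimal part has bounded geometry, and its total amplitude is finite because the topological pressure of $\Lambda$ is negative.

### 1.3. Direct consequences of the assumptions

Let $J_t(y)$ be the Jacobian of $D\varphi_t$ on $E^u_y$. Since $\Lambda$ is not an attractor, its pressure for the unstable Jacobian is negative [BoRu]. This means that there is $c_0>0$ such that, for every $\varepsilon>0$ and every $(t,\varepsilon)$-separated set $\mathsf F\subset\Lambda$,
$$\sum_{y\in\mathsf F}J_t(y)^{-1}\le C_\varepsilon e^{-c_0t}. \tag{1.3}$$

**Lemma 1.** *Under the three assumptions above, the following hold.*

**[a]** *$V_*=V(\Lambda)$.*

**[b]** *A complete orbit in $\overline\Omega$ on which $0<\inf V\le\sup V\le V_*$ lies in $\Lambda$.*

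**[c]** *Every $W^u_r(y)$, $y\in\Lambda$, contains a point of $\Lambda$ with dense forward orbit. If $\mathscr B$ meets one of these discs, it meets all of them. For each $r$, some compact set $\mathscr E_r\subset\mathscr E\cap\Omega$ meets all of them.*

**[d]** *$W^u_r(y)\subset\mathscr B\cup\mathscr E\cup\Lambda$, and $\Lambda$ has zero volume in $W^u_r(y)$.*

*Proof.* Since $U=0$ on $\Lambda$, we have $V_*\le V(\Lambda)$. For small $\varepsilon$, a path from $x_0$ to $\partial\Omega$ of action at most $V_*+\varepsilon$ ends in $\mathscr E$. Its first point $x$ outside $\mathscr B$ is not in $\mathscr E$. As $V$ does not increase along orbits, the orbit of $x$ cannot touch $\partial\Omega$. So it tends to some $K_i$ with $i\ge1$, and $V(\Lambda)\le V(K_i)\le V_*+\varepsilon$. This proves [a].

In [b], both limit sets of the orbit must lie in $\Lambda$. Its points are therefore equivalent to those of $\Lambda$.

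The local product structure, applied to $y$ and a nearby point with dense orbit, gives the first claim of [c]. Consequently, the forward images of $W^u_r(y)$ accumulate on every local unstable manifold. The other claims follow because $\mathscr B$ and $\mathscr E$ are open and $\Lambda$ is compact.

The inclusion in [d] follows from [b]. Finally, cover $\Lambda\cap W^u_r(y)$ by unstable Bowen balls centered on a maximal $(t,\varepsilon)$-separated set. Each has volume at most $C/J_t$, and (1.3) concludes. ∎

### 1.4. Characteristics and instantons

Let $\Phi_t$ be the flow of the Hamiltonian $H(x,p)=b(x)\cdot p+\frac12|p|^2$:
$$\dot x=b(x)+p,\qquad \dot p=-Db(x)^{\top}p .$$
Write $\pi(x,p)=x$. Solutions $(\xi,\eta)$ of the linearized system are called *Jacobi fields*.

The unstable manifold $\mathcal L$ of $(x_0,0)$ is an immersed Lagrangian submanifold of $\{H=0\}$. Its non-constant orbits are the *characteristics*. The action $S=\frac12\int_{-\infty}^0|p|^2dt$ is a smooth function on $\mathcal L$, and $dS=p\cdot dx$. We fix a small $s_0>0$ and parametrize each characteristic so that it crosses the sphere $\Sigma=\{S=s_0\}$ at time $0$. This defines a time function $\mathsf t$ on $\mathcal L$.

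Where $\pi|_{\mathcal L}$ is a local diffeomorphism, we view functions on $\mathcal L$ as functions of $x$. Then $p=\nabla S$, and $Q=\operatorname{Hess}S$ solves
$$\dot Q+Q\,Db+Db^\top Q+Q^2+p\cdot D^2b=0. \tag{1.4}$$
This is the case near $(x_0,0)$, where $Q$ takes a positive definite value $Q_0$. If it is the case along the whole past of $\zeta\in\mathcal L$, we define the amplitude
$$A(\zeta)=\sqrt{\det Q_0}\;\exp\Big[-\int_{-\infty}^0\big(\operatorname{div}b+\tfrac12\operatorname{tr}Q\big)(\Phi_t\zeta)\,dt\Big].$$
When $b=-(\nabla f+\ell)$, the exponential is the non-Gibbsian factor of [BR1, LMN].

An *instanton* is a characteristic that stays over $\Omega$, converges to $\hat\Lambda=\Lambda\times\{0\}$, and has total action $V_*$. We show in Section 3 that instantons exist, and that each is exponentially asymptotic to $(y(t),0)$ for an orbit $y(t)$ of $\Lambda$. The last assumption is the usual non-degeneracy condition.

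**[A$_{\rm nd}$]** Along each instanton $\gamma$, the only Jacobi fields bounded on $\mathbf R$ are the multiples of $\dot\gamma$.

We write **[A]** for the four assumptions together. By Proposition 9, an arbitrarily $C^\infty$-small time change gives both [A$_{\rm nd}$] and uniqueness of the instanton.

### 1.5. Main results

For $z\in\partial\Omega$, let $\mathcal C_\delta(z)$ be the set of points $\zeta=(z,p)\in\mathcal L$ whose past lies over $\Omega$ and for which $S(\zeta)\le V_*+\delta$. This set may be infinite.

**Theorem 1.** *Assume [A] and fix a small $\delta>0$. Then*
$$F_h=(2\pi h)^{-d/2}\int_{\partial\Omega}\ \sum_{\zeta=(z,p)\in\mathcal C_\delta(z)}\Big(b(z)+\frac p2\Big)\cdot n(z)\,A(\zeta)\,e^{-S(\zeta)/h}\,d\sigma(z)$$
*is well defined, and $h^C\le e^{V_*/h}F_h\le Ch^{-d/2}$ for small $h$. Uniformly for $x$ in compact subsets of $\mathscr B$,*
$$\mathbf E_x[\tau]=F_h^{-1}\big(1+O(h|\ln h|)\big).$$

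Here the instantons may be infinite in number and may follow chaotic orbits. The next result evaluates the rate when there is a single instanton and it ends at a periodic tip of the basin boundary.

**Theorem 2.** *Assume [A] and the following three conditions.*

*(i) The instanton $\gamma=(x(\cdot),p(\cdot))$ is unique, and $y(t)$ is periodic with period $T$. Put $y=y(0)$ and $J=J_T(y)$.*

*(ii) $D\varphi_T(y)|_{E^u}$ has a simple eigenvalue $\mu>1$, its other eigenvalues have larger modulus, and $\varpi=\lim_j\mu^jp(jT)$ exists and is non-zero.*

*(iii) The function $u(w)=\lim_j\mu^j\,\varpi\cdot(\varphi_{-jT}(w)-y)$ is positive on $W^u_r(y)\setminus(\mathscr B\cup\{y\})$.*

*Then, uniformly on compact subsets of $\mathscr B$,*
$$\frac1{\mathbf E_x[\tau]}\sim c_\gamma\,(2\pi h)^{-\frac{k+1}2}e^{-V_*/h}\int_{\mathscr E\cap W^u_r(y)}e^{-u/h}\,d\mathrm{vol}, \tag{1.5}$$
*where*
$$c_\gamma=\operatorname{dist}(b(y),E^u_y)\;({\det}'Q_y)^{-1/2}\lim_jJ^jA(\gamma(jT)),\qquad Q_y=\lim_jQ(\gamma(jT)),$$
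*and $\det'$ is the product of the non-zero eigenvalues. In particular*
$$\mathbf E_x[\tau]\sim\frac{h^{-\kappa}e^{V_*/h}}{\Theta(\ln h)},\qquad\kappa=\frac{\ln J}{\ln\mu}-\frac{k+1}2, \tag{1.6}$$
*where $\Theta$ is positive, continuous and $\ln\mu$-periodic.*

When $k=1$, which holds for every saddle set in dimension three, these conditions reduce to uniqueness.

**Theorem 3.** *Assume [A], $k=1$, and that the instanton is unique. Then (i)–(iii) hold and $\kappa=0$. Let $e$ be a unit vector of $E^u_y$ and put $\omega_j=2\pi j/\ln\mu$. Let $\sum_j\iota_je^{i\omega_js}$ be the Fourier series of the function $s\mapsto\mathbf 1_{\mathscr E}(u^{-1}(e^s))$, which is periodic near $-\infty$. Then*
$$\Theta(s)=\frac{c_\gamma}{2\pi|\varpi\cdot e|}\sum_{j\in\mathbf Z}\iota_j\,\Gamma(1+i\omega_j)\,e^{i\omega_js}.$$
*The prefactor $e^{-V_*/h}\mathbf E_x[\tau]$ converges if and only if $\Lambda$ is a single periodic orbit.*

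One might hope that the weaker law (1.6) holds generically. It does not. Define
$$\kappa_h(b)=\frac{\ln\big(e^{-V_*/h}\,\mathbf E_{x_0}[\tau]\big)}{\ln(1/h)} .$$

**Theorem 4.** *There are a domain $\Omega\subset\mathbf R^{12}$ and a non-empty open set $\mathscr O\subset C^\infty(\overline\Omega,\mathbf R^{12})$ of drifts satisfying [A$_{x_0}$], [A$_{\rm FW}$] and [A$_\Lambda$] with the following property. For every $b$ in a residual subset of $\mathscr O$,*
$$\liminf_{h\to0}\kappa_h(b)<\limsup_{h\to0}\kappa_h(b).$$

Three comments are in order.

1. Section 6.2 gives a horseshoe in dimension three to which Theorem 3 applies. It also realizes every $\kappa>1/2$ in (1.6) in dimension four. All recurrent sets in these examples are hyperbolic, so the anomalous power comes only from the roughness of the basin boundary.
2. Theorem 4 excludes, for generic drifts in $\mathscr O$, every law of the form $h^{-\kappa+o(1)}e^{V_*/h}$. We have not tried to lower the dimension.
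3. Non-hyperbolic edge states and degenerate instantons are not treated.

### 1.6. Related results

The exponential order of $\mathbf E[\tau]$ is given by [FW]. Sharp prefactors at saddle points were obtained in [BEGK] for reversible processes, in [LS, LM, LMN0] for Gibbsian ones, and in [N] for non-Gibbsian ones with a smooth orthogonal decomposition. The Riccati form of the amplitude appears in [BR2].

The folding of $\mathcal L$ into many sheets was described by Graham and Tél [GT]. Maier and Stein summed formally over these sheets near an unstable cycle [MS2]. They also predicted continuously varying powers of $h$ when an instanton ends at a source [MS1]. Log-periodic behavior of the exit *location* on a cycle was found by Day [D] and by Berglund and Gentz [BG]. The same Gamma factors occur there; see [B].

For fractal boundaries, the role of accessible periodic orbits was observed in [Gr, SBLM]. Rates for noisy piecewise linear maps were computed formally in [RMT]. Kifer [K] related pressure to the escape rate from a neighborhood of a hyperbolic set, which is of order one. We know of no published rigorous prefactor for activated escape through a chaotic set.

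Two ideas in the proofs come from other subjects. The control of a sum of WKB states by a pressure is borrowed from chaotic scattering [NZ]. The periodicity argument in Section 5.3 adapts that of Newhouse and Palis [NP] for boundary leaves.

## 2. Estimates at the logarithmic scale

Let $L=\frac h2\Delta+b\cdot\nabla$, and let $L^*$ be its formal adjoint. Put
$$M=\max_x\mathbf E_x[\tau],\qquad q(x)=1-\mathbf E_x[\tau]/M .$$
Then $0\le q\le1$, $Lq=1/M$ in $\Omega$, and $q=1$ on $\partial\Omega$.

**Lemma 2.** *For every $\varepsilon>0$ and small $h$, one has $q\le e^{-(U-\varepsilon)/h}$ on $\overline\Omega$. On compact subsets of $\mathscr E$, one has $|1-q|+|\nabla q|=O(e^{-c/h})$.*

*Proof.* We use the uniform large deviation principle on bounded time intervals [FW, Chapters 4 and 5]. Choose disjoint compact neighborhoods $\mathscr N_i\subset\Omega$ of the $K_i$ on which $U$ oscillates by at most $\varepsilon$. We take $\mathscr N_0=\overline B(x_0,\rho)$ with $\rho\le\varepsilon$, and we put $\mathscr N_\infty=\partial\Omega$.

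Let $\sigma=\tau\wedge\inf\{t\ge1:X_t\in\mathscr N_0\}$. By [A$_{\rm FW}$], every $x$ satisfies $V(x,x_0)=0$ or $U(x)=0$. Hence $U\le V_*$, and there is $T_0$ with $\mathbf P_x(\sigma\le T_0)\ge e^{-\varepsilon/2h}$ for all $x$. It follows that $\mathbf E_x[\sigma]\le e^{\varepsilon/h}$ and that $\mathbf P_x(\sigma>e^{\varepsilon/h})$ is superexponentially small.

Cut the trajectory into steps. A step ends at $\tau$, or at the first visit to $\bigcup\mathscr N_i$ occurring at least one time unit after its start. By [FW, Chapter 6, Lemma 1.9], a step has bounded duration outside an event of probability $e^{-V_*/h}$. A step starting at $x$ therefore ends in $\mathscr N_j$ with probability at most $\exp[-(U(x)-\max_{\mathscr N_j}U-\varepsilon)/h]$.

On the event $\{\tau\le e^{\varepsilon/h}\}$, erase the loops in the sequence of visited sets. At most $m+2$ steps remain, and their costs telescope. The strong Markov property and a union bound over the indices of these steps give
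$$\mathbf P_x(\sigma=\tau)\le e^{-(U(x)-C\varepsilon)/h}. \tag{2.1}$$
Applying (2.1) to successive returns to $\mathscr N_0$, we get $M\ge e^{(V_*-C\varepsilon)/h}$.

Since $M\le e^{\varepsilon/h}+\max_{\mathscr N_0}\mathbf E_x[\tau]$, we have $\min_{\mathscr N_0}q\le e^{\varepsilon/h}/M$. Let $\tau'$ be the exit time from $B(x_0,2\rho)$, so that $\mathbf E_x[\tau']\le e^{C\rho/h}$. The function $q+\mathbf E_x[\tau']/M$ is non-negative and $L$-harmonic in that ball. Harnack's inequality along a chain of balls of radius $h$ yields $\max_{\mathscr N_0}q\le e^{C\varepsilon/h}/M$. The first claim now follows from (2.1) and $q(x)\le\mathbf E_x[q(X_\sigma)]$.

On a compact subset of $\mathscr E$ we have $\mathbf E_x[\tau]\le C+e^{-c/h}M$. Elliptic estimates at scale $h$ then bound the gradient. ∎

In particular $\mathbf E_x[\tau]=M(1+O(e^{-c/h}))$ on compact subsets of $\mathscr B$. It remains to compute $M$.

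## 3. Geometry of the almost optimal characteristics

Assumption [A$_{\rm nd}$] is not used before Section 3.3.

### 3.1. Localization

For a point of $\mathcal L$ whose past lies over $\overline\Omega$, define the *gap*
$$G=S+U\circ\pi-V_* .$$
It is non-negative, and it does not decrease along characteristics. Let $\mathcal L_\delta=\{G\le\delta\}$, and let $\partial\mathcal L_\delta$ be its part over $\partial\Omega$.

We record three elementary facts.

- The velocity $v=b+p$ satisfies $|v|=|b|$ on $\{H=0\}$. It is bounded below on $\mathcal L_\delta\cap\{\mathsf t\ge0\}$ for small $\delta$, because there $V\le V_*+\delta$ and $U\le V_*+\delta-s_0$.
- Since $|\dot p|\le C|p|$, the quantity $|p(t)|^2$ is at most a constant times the action spent during a preceding interval of fixed length.
- Bending a characteristic lying over $\Omega$ during its last unit of time gives, for small $\xi$,
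$$V(x(t)+\xi)\le S(x(t),p(t))+p(t)\cdot\xi+C|\xi|^2. \tag{3.1}$$

**Lemma 3.** **[a]** *For small $\delta$, one has $|p|\le C\sqrt\delta$ and $v\cdot n\ge c$ on the part of $\mathcal L_\delta$ lying near $\partial\Omega$. Moreover $\partial\mathcal L_0=\emptyset$.*

**[b]** *The instantons are the characteristics through the non-empty compact set $\Sigma_0=\Sigma\cap\mathcal L_0$.*

**[c]** *The map $\pi|_{\mathcal L}$ is a local diffeomorphism along each instanton.*

**[d]** *For every $\varepsilon>0$ there are $T_0,\delta>0$ with the following property. If $\omega\in\Sigma$, $t\ge0$ and $\Phi_t\omega\in\mathcal L_\delta$, then $\operatorname{dist}(\omega,\Sigma_0)\le\varepsilon$, $|p|\le\varepsilon$ on $[T_0,t]$, and $\operatorname{dist}(x(\cdot),\Lambda)\le\varepsilon$ on $[T_0,t-T_0]$.*

*Proof.* [a] Such a point lies near the part of $\partial\Omega$ where $b\cdot n>0$. Its recent past thus lies over $\mathscr E$, where $V_*\le S\le V_*+\delta$. This bounds $p$. Since $p$ never vanishes on a characteristic, $\delta=0$ is impossible.

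[b] Near $x_0$, the equation $H(x,\nabla S)=0$ gives $\frac12|\dot\phi-b|^2\ge\frac d{dt}S(\phi)$. Hence $V_*\ge s_0+\min_{\pi\Sigma}U$, and $\Sigma_0\ne\emptyset$.

Suppose $G(\zeta)=0$. A limit of almost optimal paths for $U(\pi\zeta)$, restricted to a short time interval, continues the characteristic with no increase of the gap. The concatenation minimizes the action, so it solves the Euler–Lagrange equation. It is therefore the characteristic itself. By [a], $G=0$ for all later times.

Along this characteristic $V=S$ increases to some $S_\infty\in(0,V_*]$, and $p\to0$. Its limit points lie on complete orbits of $b$ in $\{V=S_\infty\}$. By Lemma 1 they lie in $\Lambda$, and $S_\infty=V_*$. Conversely, $G\to0$ along an instanton, so $G\equiv0$ on it.

[c] By minimality, the form $\int\big(|\dot\xi-Db\,\xi|^2-p\cdot D^2b(\xi,\xi)\big)dt$ is non-negative on $H^1(\mathbf R)$. For a Jacobi field, its integrand equals $\frac d{dt}(\xi\cdot\eta)$. Suppose that a Jacobi field tangent to $\mathcal L$ has $\xi(t_1)=0$, and extend $\xi$ by zero after $t_1$. The extension annihilates the form, so it is a weak solution of the Jacobi equation. Hence it vanishes identically.

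[d] The first claim follows from compactness. By Dini's theorem, $S(\Phi_s\omega)\to V_*$ uniformly on $\Sigma_0$. So, for large $T_0$ and then small $\delta$, both $S$ and $V$ are as close to $V_*$ as we wish on $[T_0-1,t]$. This gives the bound on $p$. If the last claim failed, a limit would produce a complete orbit in $\{V=V_*\}$ not contained in $\Lambda$. This contradicts Lemma 1. ∎

### 3.2. Hyperbolicity in phase space

Near $\hat\Lambda$ the set $\{H=0\}$ is a smooth hypersurface. Along the zero section, the Jacobi fields tangent to it satisfy
$$\dot\xi=Db\,\xi+\eta,\qquad\dot\eta=-Db^\top\eta,\qquad b\cdot\eta=0,\qquad\frac d{dt}(\xi\cdot\eta)=|\eta|^2. \tag{3.2}$$
Modulo the flow direction, this system is triangular with hyperbolic diagonal blocks. Thus $\hat\Lambda$ is a hyperbolic set in $\{H=0\}$, with stable and unstable dimensions $d-1$. It inherits the local product structure of $\Lambda$, so it is locally maximal. Every instanton therefore lies in the strong stable manifold of some point $\hat y=(y,0)$.

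A Jacobi field tangent to the weak unstable manifold of $\hat y$ satisfies $\xi\cdot\eta=\int_{-\infty}^0|\eta|^2$. Hence $\xi=0$ forces $\eta=0$. This Lagrangian manifold is thus locally the graph of a gradient $\nabla S^u$. The function $S^u$ and its gradient vanish on $W^{cu}(y)$, and its Hessian $Q$ is positive definite in the normal directions. In the same way, the weak stable manifold of $\hat y$ is the graph of $-\nabla S^s$, where $S^s$ is the remaining action.

Multiply (1.4), with $p=0$, by the pseudo-inverse of $Q$ and take the trace. Along orbits in $W^{cu}(y)$ this gives
$$\operatorname{div}b+\tfrac12\operatorname{tr}Q=\operatorname{div}_{W^{cu}}b-\tfrac12\tfrac d{dt}\ln{\det}'Q. \tag{3.3}$$

### 3.3. Uniform bounds

From now until the end of Section 5 we assume [A].

**Proposition 4.** *There is $\delta_0>0$ such that $\pi|_{\mathcal L}$ is a local diffeomorphism at every point of $\mathcal L_{\delta_0}$. On $\mathcal L_{\delta_0}\cap\{\mathsf t\ge-2\}$, each $x$-derivative of positive order of $S$, $\mathsf t$ and $\ln A$ is bounded.*

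*Proof.* **Backward contraction.** By [A$_{\rm nd}$], along each instanton $\mathcal L$ is transverse in $\{H=0\}$ to the weak stable manifold containing that instanton. So $T\mathcal L$, modulo the flow direction, enters the interior of an unstable cone field of $\hat\Lambda$ in finite time. This is an open condition, and $\Sigma_0$ is compact.

By Lemma 3[d] and cone invariance, along any characteristic segment in $\mathcal L_\delta$ the tangent space stays in the cone, except during initial and final intervals of bounded length. Let $Y\in T_\zeta\mathcal L$, and write $D\Phi_{-s}Y=a(s)X_H+Y^\perp(s)$ orthogonally, where $X_H$ is the Hamiltonian field. We obtain $|Y^\perp(s)|\le Ce^{-cs}|Y^\perp(0)|$ for $0\le s\le\mathsf t(\zeta)$.

Moreover $|\dot a|\le C|Y^\perp|$. If $d\mathsf t(Y)=0$, then also $|a|\le C|Y^\perp|$ on $\Sigma$. Therefore
$$|D\Phi_{-s}Y|\le Ce^{-cs}\operatorname{dist}(Y,\mathbf RX_H)\qquad\text{for }Y\in\ker d\mathsf t,\ \ 0\le s\le\mathsf t(\zeta). \tag{3.4}$$
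With $s=0$, this shows that $\ker d\mathsf t$ is uniformly transverse to $X_H$.

**Second derivatives.** Suppose that there are $\delta_j\to0$ and unit vectors $(\xi_j,\eta_j)$, tangent to $\mathcal L$ at points $\zeta_j\in\mathcal L_{\delta_j}$, with $\xi_j\to0$. By Lemma 3[c], $\mathsf t(\zeta_j)\to+\infty$. In the limit we obtain a Jacobi field along a backward orbit in the zero section, with $\xi(0)=0$ and $|\eta(0)|=1$. By (3.4), $\xi$ is bounded and $\eta$ decays as $t\to-\infty$. Then (3.2) gives $\int_{-\infty}^0|\eta|^2=0$, a contradiction. So $Q$ exists and is bounded on some $\mathcal L_{\delta_0}$.

**Higher derivatives.** Let $\mathsf T$ be a symmetric covariant tensor of positive order. If $\mathsf T(v,\cdot)$ and the Lie derivative of $\mathsf T$ along $v$ are bounded, then $\mathsf T$ is bounded. Indeed, it suffices to evaluate $\mathsf T$ on vectors of $\ker d\mathsf t$. For these, one integrates the Lie derivative back to $\Sigma$ and uses (3.4).

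For $j\ge3$, differentiate $H(x,\nabla S)=0$ respectively $j-1$ and $j$ times. This expresses $D^jS(v,\cdot)$ and the Lie derivative of $D^jS$ through derivatives of $S$ of order less than $j$. By induction, all $D^jS$ are bounded. The same induction applies to the equations $v\cdot\nabla\mathsf t=1$ and $v\cdot\nabla\ln A=-\operatorname{div}b-\frac12\Delta S$. ∎

Let $\delta\le\delta_0/2$, $\mathsf t(\zeta)\ge0$ and $\Phi_1\zeta\in\mathcal L_\delta$. By Lemma 3[a], $\pi\zeta$ stays away from $\partial\Omega$. Since $G$ and $\mathsf t$ are uniformly Lipschitz on the sheets, short segments issued from $\pi\zeta$ lift to $\mathcal L_{\delta_0}$. So $\zeta$ has a neighborhood $\mathcal D(\zeta)\subset\mathcal L_{\delta_0}$ that is a graph over the ball $B(\pi\zeta,r_0)$, with $r_0$ small and fixed.

### 3.4. Summability of the amplitudes

Integrals over $\mathcal L_\delta$ and $\partial\mathcal L_\delta$ are taken with the measures pulled back by $\pi$.

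**Proposition 5.** *For small $\delta$ and all $t\ge0$,*
$$\int_{\mathcal L_\delta\cap\{\mathsf t\ge t\}}A\,dx+\int_{\partial\mathcal L_\delta\cap\{\mathsf t\ge t\}}A\,d\sigma\le Ce^{-ct}.$$
*If $\gamma$ is an instanton and $s\ge0$, the characteristics that are in $\mathcal D(\gamma(s))$ at time $s$ contribute at most $CA(\gamma(s))$ to $\int_{\partial\mathcal L_\delta}A\,d\sigma$.*

*Proof.* Let $\mathcal Z=\mathcal D(\gamma(s))\cap\{\mathsf t=s\}$ and $\mathcal Z_t=\{\zeta\in\mathcal Z:\Phi_{t+1}\zeta\in\mathcal L_\delta\}$. We claim that
$$\int_{\Phi_t\mathcal Z_t}A\,d\mathrm{vol}_{d-1}\le CA(\gamma(s))\,e^{-c_0t/2}. \tag{3.5}$$
The proposition follows by flowing for a bounded time, using Lemma 3[a] at the boundary, and summing over integers $t$. For the first statement one takes $s=0$ and covers $\Sigma\cap\mathcal L_\delta$ by finitely many discs.

Fix $\varepsilon\ll r_0$ and a maximal $(t,\varepsilon)$-separated set $\mathsf F\subset\mathcal Z_t$. Suppose that the orbit of $\zeta'\in\mathcal Z_t$ stays $\varepsilon$-close to that of $\zeta\in\mathsf F$. By continuity, it then stays in the moving disc $\mathcal D(\Phi_{t'}\zeta)$. By Proposition 4, the left side of (3.5) is thus at most $C\sum_{\zeta\in\mathsf F}A(\Phi_t\zeta)$.

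Take $T_0$ large and $\delta$ small. By Lemma 3[d] and shadowing, the orbit of each $\zeta\in\mathsf F$ stays on $[T_0,t-T_0]$ within any prescribed distance $\varepsilon'\le\varepsilon/4$ of an orbit $\hat y_\zeta$ in $\hat\Lambda$. No reparametrization is needed, because two true orbits that stay close are exponentially close in the middle.

Split $\mathsf F$ into a bounded number of classes, according to the approximate positions of $\zeta$ and $\Phi_t\zeta$. Within a class, separation must occur during $[T_0,t-T_0]$. The points $y_\zeta(T_0)$ are then $(t-2T_0,\varepsilon/2)$-separated.

By (3.4), any limit of $T\mathcal L$ at points tending to $\hat y$ with $\mathsf t\to\infty$ consists of vectors bounded in the past. It is therefore the weak unstable space of $\hat y$. So we can arrange that $\operatorname{div}b+\frac12\operatorname{tr}Q$ differs by at most $c_0/2$ along the two orbits. Then (3.3) gives
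$$A(\Phi_t\zeta)\le CA(\gamma(s))\,e^{c_0t/2}\,J_{t-2T_0}(y_\zeta(T_0))^{-1},$$
and (1.3) proves (3.5). ∎

### 3.5. The sheet along an instanton

Let $\gamma$ be an instanton asymptotic to $\hat y(t)$, and let $\zeta\in\mathcal D(\gamma(t))\cap\{\mathsf t=t\}$. By (3.4),
$$|\Phi_{-s}\zeta-\gamma(t-s)|\le Ce^{-cs}|\zeta-\gamma(t)|.$$
At time $t/2$, the orbit of $\zeta$ is therefore exponentially close to $\hat y(t/2)$. Afterwards, its distance to the strong unstable manifolds of $\hat y(\cdot)$ grows by at most a bounded factor. Indeed, the transverse dynamics along $\hat y$ does not expand, and the distance to $\hat y$ is integrable in time.

Hence the disc $\mathcal D(\gamma(t))\cap\{\mathsf t=t\}$ is $O(e^{-ct})$-close to the strong unstable manifold of $\hat y(t)$. Saturating by the flow and interpolating with Proposition 4, we get
$$S=V_*+S^u+O(e^{-ct})\quad\text{on }\mathcal D(\gamma(t)),\text{ in each }C^j. \tag{3.6}$$
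Moreover, if $\zeta\in\mathcal D(\gamma(t))$ and $\pi\zeta$ is within $O(e^{-ct})$ of $W^u_r(y(t))$, with $r\ll r_0$, then
$$|\Phi_{-s}\zeta-\gamma(t-s)|\le C(e^{-ct}+re^{-cs}),\qquad0\le s\le t. \tag{3.7}$$

**Lemma 6.** *Suppose that a point of the inner half of $\mathcal D(\gamma(t))$ lies over a fixed compact subset of $\mathscr E\cap\Omega$ and has $S\le V_*+h$. Then*
$$F_h\ge c\,h^{d/2}A(\gamma(t))\,e^{-V_*/h}.$$
*In particular $F_h\ge h^Ce^{-V_*/h}$.*

*Proof.* Near this point $U=0$, so $S\ge V_*$. The bound on $Q$ then gives $|p|\le C\sqrt h$. All characteristics crossing the disc within distance $h$ of the point therefore leave $\Omega$ in bounded time, with action at most $V_*+Ch$. Their exit points fill an area at least $ch^{d-1}$, which proves the inequality.

By (3.6), the point over any $w\in W^u_r(y(t))\cap\mathscr E_r$ satisfies the hypothesis when $t=C|\ln h|$. Since $A(\gamma(t))\ge ce^{-Ct}$, the last claim follows. ∎

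## 4. Construction of a quasi-mode and proof of Theorem 1

### 4.1. The quasi-mode

Near $x_0$, put $f=S/2$ and $\ell=-b-\nabla f$. Then $\ell\cdot\nabla f=0$. Extend $f$ to a strictly convex function that is quadratic at infinity, and cut $\ell$ off where $f$ has not been modified. We may assume that the new drift equals $b$ on $\pi\{\mathsf t\le2\}$.

We apply [LMN, Theorem 2], which extends results of Sheu and Mikami. It states that the invariant density of the new drift is $h^{-d/2}e^{-2f/h}$ times a function with a full expansion in powers of $h$, in every local $C^j$ norm. The leading term is $(2\pi)^{-d/2}A$. Hence $L^*\rho=0$ has, on $\{\mathsf t\le2\}$, an exact solution
$$(2\pi h)^{-d/2}A\,(1+hr_h)\,e^{-S/h},$$
with $r_h$ bounded in $C^2$.

Cut $r_h$ off between $\mathsf t=0$ and $\mathsf t=1$. The same expression then defines a positive function $\rho_h$ on all of $\mathcal L_\delta$. The eikonal and transport equations give $L^*(Ae^{-S/h})=\frac h2(\Delta A)e^{-S/h}$. By Proposition 4,
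$$L^*\rho_h=0\ \text{ on }\{\mathsf t\le0\},\qquad|L^*\rho_h|\le C_0h\rho_h\ \text{ on }\{\mathsf t\ge0\}.$$

We now give this error a sign. For small fixed $\varepsilon$, let $\psi(t)=\frac h\varepsilon\ln(1+e^{\varepsilon t/h})$ for $t\ge-1$, and cut $\psi$ off so that it vanishes for $t\le-2$. Then $0<\psi'\le1$ and $0\le h\psi''\le\varepsilon\psi'$ for $t\ge-1$, and $\psi'\ge\frac12$ for $t\ge0$. Put
$$g_\pm=\exp\big(\pm4C_0h\,\psi(\mathsf t)\big).$$
For any function $g$,
$$L^*(g\rho_h)=gL^*\rho_h+\rho_h\Big(-(v+O(h))\cdot\nabla g+\frac h2\Delta g\Big). \tag{4.1}$$
Since $v\cdot\nabla\mathsf t=1$, on $\{\mathsf t\ge-1\}$ we find
$$L^*(g_\pm\rho_h)=g_\pm L^*\rho_h\mp4C_0h\,\psi'(\mathsf t)\,g_\pm\rho_h\,\big(1+O(h)+O(\varepsilon)\big).$$
Therefore
$$\pm L^*(g_\pm\rho_h)\le Ce^{-c/h}\rho_h\,\mathbf 1_{\{-2\le\mathsf t\le-1\}}\quad\text{on }\mathcal L_\delta. \tag{4.2}$$

Finally, replace $U$ by a smooth uniform approximation in the definition of $G$, and compose with a cut-off. This yields a function $\chi:\mathcal L_\delta\to[0,1]$ with bounded derivatives, equal to $1$ on $\{G\le\delta/4\}$ and to $0$ on $\{G\ge3\delta/4\}$.

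### 4.2. Green's formula on the Lagrangian manifold

**Proposition 7.** *Let $\theta:\mathcal L_\delta\to[0,1]$ be smooth, with bounded derivatives, and equal to $1$ on $\{\mathsf t\le1\}$. Assume that $\theta\equiv1$, or that $\theta$ vanishes near $\partial\mathcal L_\delta$. Then*
$$(1-Ch)F_h^--Ce^{-(V_*+c)/h}\le\frac1M\le(1+Ch)F^+_h+Ce^{-(V_*+c)/h},$$
*where*
$$(2\pi h)^{d/2}F_h^\pm=\int_{\partial\mathcal L_\delta}\theta\,\Big(b+\frac p2\Big)\cdot n\;g_\pm Ae^{-S/h}d\sigma+\int_{\operatorname{supp}\nabla\theta}q\chi\,\big(-v\cdot\nabla\theta+O(h)\big)g_\pm Ae^{-S/h}dx .$$

*Proof.* Let $\rho=\theta\chi g_\pm\rho_h$, and lift $q$ to $\mathcal L_\delta$. Green's formula reads
$$\frac1M\int\rho=\int q\,L^*\rho+\int_{\partial\mathcal L_\delta}\Big(b\cdot n\,\rho-\frac h2\partial_n\rho+\frac h2\rho\,\partial_nq\Big).$$
There is no term at $\mathsf t=+\infty$, by Proposition 5 and the bound $g_\pm\le Ce^{4C_0h\mathsf t}$ for $\mathsf t\ge0$. The same proposition and Laplace's method at $x_0$ give $\int\rho=1+O(h)$.

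By Lemma 2, for every $\varepsilon'>0$ and small $h$,
$$q\,e^{-S/h}\le e^{-(V_*+G-\varepsilon')/h}.$$
Together with Proposition 5, this shows that the terms containing derivatives of $\chi$ are $O(e^{-(V_*+c)/h})$. So is the contribution of the right side of (4.2). Because $q\ge0$, the rest of $\int q\theta\chi L^*(g_\pm\rho_h)$ has the required sign. The terms with derivatives of $\theta$ are given by (4.1).

On the boundary, $\partial_nq=O(e^{-c/h})$ by Lemma 2. Where $\chi=1$, we have $-\frac h2\partial_n\rho=(\frac12p\cdot n+O(h))\rho$. The remaining part of the boundary has $S\ge V_*+\delta/4$ and is negligible. Since $(b+\frac p2)\cdot n\ge c$, the result follows. ∎

### 4.3. Proof of Theorem 1

The bounds on $F_h$ follow from Proposition 5 and Lemma 6. Apply Proposition 7 with $\theta\equiv1$. For large $C_1$, these two results show that the part $\{\mathsf t\ge C_1|\ln h|\}$ contributes $O(hF_h)$ to both $F_h^\pm$ and $F_h$. On the remaining part, $g_\pm=1+O(h|\ln h|)$. Hence $1/M=F_h(1+O(h|\ln h|))$, and Lemma 2 concludes the proof. ∎

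## 5. Proofs of Theorems 2 and 3

### 5.1. Action and amplitude near a periodic orbit

We assume (i) and (ii), except that $\mu<-1$ is allowed in this subsection. Let $O$ be the periodic orbit. On $W^u_r(y)$, the maps $\varphi_{-jT}$ contract like $|\mu|^{-j}$. So the limit defining $u$ exists in $C^1$, and $u\circ\varphi_T=\mu u$.

The pairs $(t,w)$ with $w\in W^u_r(y(t))$ form the universal cover of the local weak unstable manifold of $O$. We extend $u$ to this cover as a function constant along orbits. Then $u(t+T,w)=\mu^{-1}u(t,w)$.

Restrict $S|_{\mathcal D(\gamma(t))}$ to a small disc normal to $W^{cu}$ at $w$. By (3.6), for large $t$ this restriction has a unique, non-degenerate minimum point $x_t(w)$. Moreover $x_t(w)-w=O(e^{-ct})$ in $C^1$. Let $\bar S(t,w)$ be the minimum value.

**Lemma 8.** *For small $r$, uniformly in $w$,*
$$\bar S(t,w)=V_*+u(t,w)+o(|\mu|^{-t/T}).$$
*Moreover, $J^jA(x_{t+jT}(w))$ converges, uniformly for $t\in[0,T]$, to a positive continuous function $A^u(t,w)$. The measure $A^u({\det}'Q)^{-1/2}d\mathrm{vol}$ on the cover is invariant under the flow.*

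*Proof.* We treat $t=jT$; the other phases are handled identically and uniformly. Consider the characteristic through the point over $x_t(w)$, timed so as to be there at time $jT$. Let $P_i$ be $\mu^i$ times its momentum at time $iT$. By (3.7),
$$P_{i+1}=(\mathsf M+R_i)P_i,\qquad\mathsf M=\mu\,D\varphi_T(y)^{-\top},\qquad|R_i|\le C(e^{-ci}+re^{-c(j-i)}).$$
Also $P_i\to\mu^ip(iT)$ for fixed $i$ as $j\to\infty$.

Write $P=P^0+P^-+P^+$ according to the simple eigenvalue $1$ of $\mathsf M$, its eigenvalues of modulus less than $1$, and those of modulus greater than $1$. The last component lies in $(E^u_y)^\perp$.

At the final time, $P_j$ is tangent to $W^{cu}$ by the definition of $x_t(w)$. It also satisfies $b\cdot P_j=o(|P_j|)$, because $H=0$. Since $T_yW^{cu}\cap b^\perp\cap(E^u_y)^\perp=\{0\}$, it follows that $|P_j^+|\le C|P_j^0+P_j^-|$.

Choose $i_0$ and $r$ so that $\sum_{i=i_0}^{j}|R_i|$ is small. Apply variation of constants, forward from $i_0$ for $P^0$ and $P^-$, and backward from $j$ for $P^+$. This first gives $\sup_i|P_i|\le C$, and then
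$$|P_i^\pm|+|P^0_{i+1}-P^0_i|\le C(e^{-ci}+e^{-c(j-i)}).$$
Hence $\lim_{i\to\infty}\limsup_{j\to\infty}|P_{j-i}-\varpi|=0$.

For $\xi$ tangent to $W^u_r(y)$ at $w$, and for fixed $i$, the equation for the momentum gives
$$P_j\cdot\xi=P_{j-i}\cdot\mu^iD\varphi_{-iT}(w)\xi+o(1).$$
Letting $j\to\infty$ and then $i\to\infty$, we get $P_j\cdot\xi\to du(\xi)$. Thus $\mu^jd_w\bar S(jT,\cdot)\to du$ uniformly.

It remains to fix the constant. At $\gamma(jT)$ we have $\nabla S=O(|\mu|^{-j})$ and $S=V_*+O(\mu^{-2j})$. So $\bar S=V_*+O(\mu^{-2j})$ on the normal disc through this point. The foot of that disc tends to $y$, and $\nabla\bar S=O(|\mu|^{-j})$. Therefore $\bar S(jT,y)=V_*+o(|\mu|^{-j})$, which proves the first claim.

By (3.3), the integral of $\operatorname{div}b+\frac12\operatorname{tr}Q$ over $O$ is $\ln J$. By (3.6) and (3.7), at time $s$ this integrand differs along our characteristic from its value on $O$ by $O(e^{-cs}+e^{-c(t-s)})$. Dominated convergence at both ends of $[0,t]$ gives the limit $A^u$. It satisfies the transport equation, so the invariance follows from (3.3). ∎

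### 5.2. Proof of Theorem 2

Near $O\times\{0\}$ in $\{H=0\}$, choose smooth functions $n_u,n_s\ge0$ that vanish exactly on the local weak stable and weak unstable manifolds respectively. We require $\dot n_u\ge cn_u$ and $\dot n_s\le-cn_s$. Let $\mathcal N=\{n_u\le\varepsilon,\ n_s\le\varepsilon\}$, with $\varepsilon$ small compared with $r^2$.

For large $T_0$ and small $\delta$, the set $\mathcal L_\delta\cap\{\mathsf t=T_0\}$ lies in $\mathcal N\cap\{n_u<\varepsilon/4\}$. Define $\theta=1$ before time $T_0$, then $\theta=\theta_0(n_u)$ until the first exit from $\mathcal N$, and $\theta=0$ afterwards. Here $\theta_0$ decreases from $1$ to $0$ on $[\varepsilon/4,3\varepsilon/4]$. During this first passage, the characteristics stay in the discs $\mathcal D(\gamma(t))$. We apply Proposition 7 with this $\theta$.

Let $Y_0$ be the compact set of pairs $(t,w)$ with $0\le t\le T$, $w\notin\mathscr B$ and $n_u(w,0)\in[\varepsilon/4,3\varepsilon/4]$. By (iii), $u\ge c>0$ on a neighborhood $Y$ of $Y_0$ in $\{0\le t\le T\}$.

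Uniqueness of the instanton gives $G>0$ on $\operatorname{supp}\nabla\theta$. On the $j$-th turn, (3.6) gives $G=S^u+U+o(1)$. Hence, for small $\delta$, the integral in Proposition 7 involves only large $j$ and normal discs over $Y$.

By Lemma 2, $q\chi\to1$ near points $w\in\mathscr E$ and $q\chi\to0$ near points $w\in\mathscr B$. By Lemma 1[d], this covers almost every $w$. Apply Laplace's method on the normal discs, which have dimension $d-k-1$, and use Lemma 8. We obtain
$$\frac1M\sim(2\pi h)^{-\frac{k+1}2}e^{-V_*/h}I(h),$$
$$I(h)=\sum_{j\in\mathbf Z}J^{-j}\int_{Y\cap\mathscr E}e^{-\mu^{-j}u/h}\,(-\dot\theta)\,A^u({\det}'Q)^{-1/2}\,d\mathrm{vol}.$$
To justify the summation, write $j=j_h+i$ with $\mu^{-j_h}\asymp h$. After division by $J^{-j_h}$, the terms are dominated by $CJ^{-i}e^{Ch|i|}e^{-c\mu^{-i}}$, which is summable uniformly in small $h$.

By Lemma 1[c], $I(h)>0$. Also $I(h/\mu)=I(h)/J$. This proves (1.6).

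Finally, $I(h)$ is the integral of $\mathbf 1_{\mathscr E}e^{-u/h}(-\dot\theta)$ over the whole cover, against the invariant measure of Lemma 8. Along each orbit other than the periodic one, $\mathbf 1_{\mathscr E}e^{-u/h}$ is constant and $\int(-\dot\theta)dt=1$. So $I(h)$ is the flux of that function through $W^u_r(y)$, up to an error $O(e^{-c/h})$ coming from the orbits that miss this disc. The flux density is continuous and equals $c_\gamma$ at $y$, where the integral concentrates. This proves (1.5). ∎

### 5.3. Proof of Theorem 3

**The limit orbit is periodic.** Choose $\xi_0$ with $p(0)\cdot\xi_0<0$. Keep the control $p(t)$ of the instanton, and solve
$$\dot x^\varepsilon=b(x^\varepsilon)+p(t),\qquad x^\varepsilon(0)=x(0)+\varepsilon\xi_0 .$$
For small $\varepsilon>0$, (3.1) gives $V(x^\varepsilon(t))<V_*$ as long as the solution stays in $\Omega$. Hence $x^\varepsilon(t)\notin\mathscr E$.

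The vector $\xi=\partial_\varepsilon x^\varepsilon|_{\varepsilon=0}$ has $p\cdot\xi$ constant, while $p$ decays exponentially. So $\xi$ grows exponentially, and it eventually enters the unstable cone of $\Lambda$. For large $t$, the initial arc of length $r$ of the curve $\varepsilon\mapsto x^\varepsilon(t)$ is then tangent to that cone, and it shrinks exponentially in the past. It is therefore $o(1)$-close to one half $W_-(t)$ of $W^u_r(y(t))$. These halves correspond to each other under the flow.

Suppose that $W_-(t)$ contains a point of $\Lambda$ at a distance in $(0,r/2]$ from $y(t)$. At a later time $t'$, that point is at distance $r/2$. Then $W_-(t')$ meets the compact set $\mathscr E_{r/4}\subset\mathscr E$. For large $t$ this is impossible.

Now take large times $t_1\ll t_2$ such that $y(t_1)$ and $y(t_2)$ are very close and the two halves point the same way. Suppose that their local weak stable manifolds, which are hypersurfaces, are distinct. Then one of them crosses the half attached to the other point. By the local product structure, the crossing point is in $\Lambda$, which we have just excluded.

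So the two hypersurfaces coincide. The flow at a time close to $t_2-t_1$ then contracts the local strong stable manifold of $y(t_1)$ into itself, and it has a fixed point there. We may therefore take $y(t)$ periodic.

**Conditions (ii) and (iii).** Let $\mu$ be the unstable multiplier. The equation $\dot p=-Db(x(t))^\top p$ is an exponentially small perturbation of a periodic equation whose decaying solutions form a line. Since $p\neq0$ and $p\to0$, the sequence $\mu^jp(jT)$ converges to a non-zero $\varpi$ in that line. Thus $\varpi\cdot e\ne0$, and $u$ is a coordinate on $W^u_r(y)$.

Let $w\in\mathscr E\cap W^u_r(y)$. For large $j$ we have $x_{jT}(w)\in\mathscr E$, so $\bar S(jT,w)\ge V_*$. Lemma 8 forces $\mu>0$ and $u(w)>0$. By Lemma 1, every point of $W^u_r(y)\setminus\mathscr B$ is a limit of such points $w$. This proves (iii).

**The prefactor.** Here $J=\mu$, so $\kappa=0$. In (1.5), substitute $u=he^s$. The formula for $\Theta$ follows from
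$$\int_{\mathbf R}e^{i\omega s}e^{s-e^s}ds=\Gamma(1+i\omega).$$
The Gamma function has no zeros. So $\Theta$ is constant exactly when $\mathscr E$ has full measure in $\{u>0\}$.

If $\Lambda=O$, this arc is connected, is covered by $\mathscr B$ and $\mathscr E$, and meets $\mathscr E$. So it lies in $\mathscr E$. If $\Lambda\ne O$, the arc contains a point of $\Lambda$, by Lemma 1[c]. Since $\{u<0\}\subset\mathscr B$, the same lemma shows that $\mathscr B$ meets the arc in a non-empty open set. ∎

## 6. On the assumptions, examples, and proof of Theorem 4

### 6.1. Time changes

Multiplying $b$ by a positive function preserves its orbits. It multiplies the second integrand in (1.1) by that function.

**Proposition 9.** *Assume [A$_{x_0}$], [A$_{\rm FW}$] and [A$_\Lambda$], and let $\gamma$ be an instanton. There are time changes, supported near $\pi\Sigma$ and arbitrarily $C^\infty$-close to $1$, that preserve these assumptions and the instanton $\gamma$, and for which*
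$$G(\Phi_2\omega)\ge c\operatorname{dist}(\omega,\gamma(0))^2,\qquad\omega\in\Sigma. \tag{6.1}$$
*Inequality (6.1) implies that $\gamma$ is the only instanton and that [A$_{\rm nd}$] holds.*

*Proof.* Use $(\omega,\mathsf t)$ as coordinates near $\pi\Sigma$. Multiply $b$ by $1+\varepsilon\chi_1(\mathsf t)\varrho(\omega)$. Here $\chi_1\ge0$ is a bump function supported in $(-1,1)$, and $\varrho$ is smooth and comparable to $\operatorname{dist}(\omega,\gamma(0))^2$.

No cost decreases, and $\gamma$ remains a characteristic with the same action. So $V_*$ is unchanged and the assumptions persist. Any other characteristic crosses the shell at a distance from $\gamma$ comparable to its initial distance. It pays an extra cost proportional to the square of that distance, which is (6.1).

Uniqueness is then clear. For large $t$ we have $U\le S^s$ near $x(t)$. Hence $S+S^s-V_*$ grows quadratically in the directions transverse to the instanton. The graphs of $\nabla S$ and $-\nabla S^s$ thus have only $\dot\gamma$ as a common tangent direction. A bounded Jacobi field is tangent to both graphs, so [A$_{\rm nd}$] holds. ∎

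The inequalities in [A$_\Lambda$] can also be arranged by a time change, in general a large one. Assume [A$_{x_0}$] and [A$_{\rm FW}$], and suppose that the unstable manifolds of the basic set $\Lambda$ meet both $\mathscr B$ and $\mathscr E$. Suppose also that $V(\Lambda,\cdot)>2c$ on the other classes $K_i$, $i\geq2$, and on $\{b\cdot n\le0\}$.

Slow the flow down inside $\{V(\Lambda,\cdot)<c\}$ only, along a path from $x_0$ to $\Lambda$. Then $V(\Lambda)$ becomes as small as we wish. Reaching the other sets still costs at least $c$.

### 6.2. A family of examples

Let $f_1$ be an inward pointing vector field on a ball $\mathsf B\subset\mathbf R^{d-1}$, with hyperbolic chain recurrent set. Let $\mathcal A$ be an attracting basic set of $f_1$ that is not an equilibrium. Any such flow on a smooth trapping region in $\mathbf R^{d-1}$ extends to a ball, by using the gradient of a Morse function on the complement.

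Let $N\subset\mathcal A$ be closed and invariant, let $g\ge0$ be smooth with zero set $N$, and let $a>0$. Choose a smooth function $\Psi(z)$ with the following properties.

- Its only critical points are a non-degenerate minimum $\Psi(-3)=0$ and the point $z=0$.
- $\Psi(z)=\Psi(0)-az^2$ for $z\ge-1$.
- $\Psi(-4)>\Psi(0)$.

Let $z(t)$ be a solution of $\dot z=\Psi'(z)/2$ going from $-3$ to $0$. Choose a curve $w(t)$ that equals $0$ while $z(t)\le-2$ and follows an orbit of $N$ once $z(t)\ge-1$. Choose an inward pointing field $f(w,z)$, equal to $-w$ for $z\le-2$ and to $f_1$ for $z\ge-1$, such that $f(w(t),z(t))=\dot w(t)$. Put
$$b(w,z)=\big(f(w,z),\,-\tfrac12\Psi'(z)-\tilde g\big),\qquad\tilde g=\chi_2(z)g(w),$$
where $\chi_2$ increases from $0$ at $z=-1$ to $1$ at $z=-\frac12$. Let $\Omega$ be $\mathsf B\times(-4,R)$ with rounded corners, where $R>\max g/a$. We speed $f$ up near $\partial\mathsf B$ so that $V>\Psi(0)$ there.

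The stable equilibrium is $x_0=(0,-3)$. Define
$$Z(w)=\int_0^\infty e^{-at}g(w_t)\,dt,$$
where $w_t$ is the $f_1$-orbit of $w$. For $z\ge-\frac12$, the quantity $z-Z(w)$ is multiplied by $e^{at}$ along orbits. So $\{z<Z\}\subset\mathscr B$ and $\{z>Z\}\subset\mathscr E$. The classes $K_i$, $i\ge1$, are the graphs of $Z$ over the basic sets of $f_1$, and they are hyperbolic. Let $\Lambda$ be the graph over $\mathcal A$.

For a path $\phi=(w,z)$,
$$\tfrac12|\dot\phi-b|^2=\tfrac d{dt}\Psi(z)+\tfrac12|\dot w-f|^2+\tfrac12\big(\dot z-\tfrac12\Psi'+\tilde g\big)^2+\Psi'\tilde g ,$$
and $\Psi'\tilde g\ge0$ for $z\le0$. Hence reaching $\{z\ge0\}$ costs at least $\Psi(0)$. Paths whose cost tends to this value converge, up to time shifts, to $(w(t),z(t))$.

It follows that $V(\Lambda)=\Psi(0)$, and that this curve is the only instanton. Its momentum is $\Psi'(z(t))\,dz$. Since $\mathcal A$ is an attractor, $V(\Lambda,K_i)>0$ for $i\ge2$, and therefore $V(K_i)>\Psi(0)$. The first three assumptions are thus satisfied.

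**Anomalous exponents.** Let $d=4$, let $\mathcal A$ be the suspended Plykin attractor, and let $N$ be a periodic orbit with unstable exponent $\lambda>a$. Apply Proposition 9. Then $\mu=e^{aT}$ and $J=e^{(a+\lambda)T}$, and $\varpi$ is a positive multiple of $dz$.

Since $e^{-at}z$ does not increase along orbits near $N$, we have $u\ge cz$. A point of $W^u_r(y)\setminus\mathscr B$ other than $y$ has $z>0$, because $z\ge Z$ and $Z>0$ off $N$. So Theorem 2 applies, with
$$\kappa=\frac\lambda a-\frac12 .$$
As $a$ varies, this takes every value in $(\frac12,\infty)$.

**A horseshoe.** Let $d=3$, and let $\mathcal A=N$ be an attracting cycle around a source. Then $\Lambda$ is a saddle cycle. Modify its return map inside a small square, so that the image of the square crosses it three times, in the shape of a Z.

The new invariant set is a suspended horseshoe. Its unstable manifolds leave the square through the same two ends as before, one leading to $\mathscr B$ and the other to $\mathscr E$. After the two time changes of Section 6.1, Theorem 3 applies.

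### 6.3. Proof of Theorem 4

**The model.** Let $\mathsf A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and let $\mathcal A$ be the mapping torus of $\mathsf A^l\times\mathsf A$ on $\mathbf T^2\times\mathbf T^2$. It fibers over the mapping torus $N$ of $\mathsf A$. We identify $N$ with the submanifold coming from $\{0\}\times\mathbf T^2$.

Multiply the suspension field by a positive function on $N$. We choose this function so small that the field on $N$ has derivative of norm at most $1$. We also require that it equal its minimum on one periodic orbit $O_1$, and $45$ times its minimum on another periodic orbit $O_2$.

The manifold $\mathcal A$ is parallelizable and five-dimensional, so it embeds in $\mathbf R^{11}$ with trivial normal bundle. We contract the normal directions at the fast stable rate, and apply Section 6.2. We can arrange that near $N\times\{0\}$, which we also call $N$, there are coordinates $\nu\in N$, $\alpha\in\mathbf R$, $\beta\in\mathbf R^7$ and $z$ in which $\nu$ follows the flow of $N$ and
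$$\dot\alpha=\lambda(\nu)\alpha,\qquad\dot\beta=-\lambda(\nu)\beta,\qquad\dot z=az-\alpha^2-|\beta|^2 .$$
Taking $l$ large, we may choose $a=\frac1{10}\min\lambda\ge100$. Then $\lambda=\lambda_1=10a$ on $O_1$, and $\lambda=\lambda_2=450a$ on $O_2$. Call this drift $b_0$.

Let $\mathscr V=\{|\alpha|,|\beta|,|z|\le r\}$, with $r$ small. Because $\lambda\ge10a$, we have $Z\ge c|\alpha|^{1/10}$ in $\mathscr V$. Also, the compact set
$$\mathscr K=\{\alpha=0,\ |\beta|\le r,\ z=r/2\}$$
lies in $\mathscr E$.

Let $\mathscr O$ be a small neighborhood of $b_0$. The hyperbolic chain recurrent set persists in $\mathscr O$. The cost $V(x,y)$ depends continuously on $b\in\mathscr O$. Upper semicontinuity is clear. Lower semicontinuity follows by erasing loops as in Lemma 2, which leaves boundedly many pieces of bounded duration. So the first three assumptions hold throughout $\mathscr O$.

By [HPS], $N$ persists as a normally hyperbolic manifold $N_b\subset\Lambda$, which is the maximal invariant set of $\mathscr V$. It carries a transitive Anosov flow containing the continuations of $O_1$ and $O_2$.

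Fix a time $t_0$ after which the instanton of $b_0$ lies well inside $\mathscr V$.

**Step 1: how almost optimal characteristics leave $\mathscr V$.** Let $b\to b_0$ and $\delta\to0$. Characteristics in $\mathcal L_\delta$ then converge, on bounded time intervals, to the instanton of $b_0$. Suppose that they leave $\mathscr V$ after $t_0$, while still in $\mathcal L_\delta$. Their exit times then tend to infinity and their exit momenta tend to zero.

A limit of the exit points has $U=0$, and its backward orbit lies in $\mathscr V$. It therefore satisfies $\beta=0$ and $z\ge c|\alpha|^{1/10}$. Thus, if $\mathscr O$ and $\delta$ are small, any such exit takes place at a large time, at a point where
$$z=r,\qquad|\alpha|\le r/3,\qquad|\beta|\le r/3 .$$

**Step 2: instantons do not leave $\mathscr V$.** Let $(x,p)$ be an instanton of $b\in\mathscr O$ that stays in $\mathscr V$ during $[t_0,t_1]$. Consider again the equation $\dot{\tilde x}=b(\tilde x)+p(t)$.

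In the box of size $3r$, its linearization is close to block diagonal. The blocks have norm at most $1$ for $\nu$, and equal $\lambda$, $-\lambda$ and $a$ for $\alpha$, $\beta$ and $z$. So the cone $|(\xi_\nu,\xi_\beta)|\le\frac12|(\xi_\alpha,\xi_z)|$ is forward invariant, and it is expanded at rate at least $a/2$. For solutions lying in this cone, the inequality $|\xi_\alpha|\le|\xi_z|$ is backward invariant.

Let the $(\alpha,z)$-plane through $x(t_0)$ evolve until time $t_1$. Assume that $x(t_1)$ is either an exit point as in Step 1, or close to $N_b$. By expansion, the segment from $(\alpha,z)(x(t_1))$ to $(0,r/2)$ lifts to the evolved surface. This gives a solution $\tilde x$ with
$$\tilde x(t_1)\in\mathscr K,\qquad|\tilde x(t)-x(t)|\le Ce^{-a(t_1-t)/2}\quad\text{on }[t_0,t_1]. \tag{6.2}$$

If $x(t_1)$ is an exit point, the segment satisfies $|\xi_\alpha|\le-\xi_z$. Then $\xi=\tilde x(t_0)-x(t_0)$ is very small and satisfies $|\xi|\le-C\xi_z$. Since $p(t_0)$ is close to a fixed positive multiple of $dz$, (3.1) shows that $\tilde x$ reaches $\mathscr K\subset\mathscr E$ at a cost below $V_*$. This is impossible. After shrinking $\mathscr O$, all instantons therefore stay in $\mathscr V$ after $t_0$, and they converge to $N_b$.

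**Step 3: the limit orbit can be prescribed.** We claim that, for $i=1$ and for $i=2$, the drifts that satisfy (6.1) and whose instanton is asymptotic to $O_i$ are dense in $\mathscr O$.

Take $b\in\mathscr O$. By Proposition 9 we may assume (6.1). Consider the auxiliary system
$$\dot x=b+sP,\qquad\dot P=\big(\tfrac a2-Db^\top\big)P,\qquad\dot s=-\tfrac a2s,$$
for which $(x,sP)$ is an orbit of $\Phi$. The manifold $N_b\times\{0\}\times\{0\}$ is normally hyperbolic for this system, with normal rates at least $40$ and tangential rates at most $2$. By [HPS], its local stable manifold is $C^3$, has dimension $d+1$, and is fibered over $N_b$ by the asymptotic phase.

Slice it at a small fixed $s>0$ and put $p=sP$. We obtain a $d$-dimensional manifold $\mathcal L^s\subset\{H=0\}$. Its tangent Jacobi fields satisfy $|\xi|\le Ce^{2t}$ and $|\eta|\le Ce^{-40t}$. So $\mathcal L^s$ is Lagrangian, and by (3.2) it is a graph near $N_b$.

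We write this graph as $p=-\nabla U_N$, with $U_N=0$ on $N_b$. Then $U\le U_N$. The points of $\mathcal L^s$ asymptotic to $O_i$ are dense, because the stable manifold of $O_i$ is dense in $N_b$.

Let $\omega\in\mathbf R^{d-1}$ be local coordinates on $\Sigma$ centered at $\gamma(0)$, extended smoothly to $\Sigma$. Put
$$b_\vartheta=\big(1+\chi_1(\mathsf t)\,\vartheta\cdot\omega\big)b .$$
For small $\vartheta$, an instanton of $b_\vartheta$ is close to $\gamma$ on a long time interval. By Step 2 it stays in $\mathscr V$ with small momentum. So, after a fixed large time $T_0$, it stays in the domain of $U_N$. There
$$\tfrac12|p|^2=\tfrac12|p+\nabla U_N|^2-\tfrac d{dt}U_N(x),$$
and minimality forces $p=-\nabla U_N$.

Let $\Pi$ be a section through $x(T_0)$, and let $S_\vartheta$ be the action of $b_\vartheta$ on the sheet near $\gamma(T_0)$. The instanton crosses $\Pi$ at a critical point of $(S_\vartheta+U_N)|_\Pi$. For $\vartheta=0$ this critical point is non-degenerate, by (6.1).

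By (1.1), $\partial_\vartheta S_\vartheta|_{\vartheta=0}=\frac12\,\omega\int\chi_1|p|^2dt$. This map has an invertible differential on $\Pi$ at $x(T_0)$. By the implicit function theorem, the crossing point is a local diffeomorphism of $\vartheta$. So, for arbitrarily small $\vartheta$, the instanton is asymptotic to $O_i$. One more application of Proposition 9 proves the claim.

**Step 4: bounds on the exponent.** Fix a drift as in Step 3. Theorem 1 applies to it. By (3.3), $-t^{-1}\ln A(\gamma(t))$ tends to the sum of the positive exponents of $O_i$. This sum lies in $[\lambda_i,1.2\lambda_i]$.

For the upper bound, use (6.2) with $t_1=\frac2a|\ln h|+C$. Stop $\tilde x$ a bounded time before $t_1$, so that it remains within $r_0/2$ of the instanton. Its end point lies in a fixed compact subset of $\mathscr E\cap\Omega$. Lift $\tilde x$ to the discs $\mathcal D(\gamma(t))$. Along the lift, $S$ increases by at most the action of $\tilde x$, so $S\le V_*+h$ at the end. Lemma 6 gives
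$$\limsup_{h\to0}\kappa_h\le6+2.4\,\lambda_i/a. \tag{6.3}$$

For the lower bound, Proposition 5 allows us to discard the characteristics that exit with $S>V_*+\sqrt h$. By (6.1), any other exiting characteristic $\gamma'$ starts within $Ch^{1/4}$ of $\gamma$.

Split $\gamma'-\gamma$ into its fast part, made of $\alpha$ and of the momentum conjugate to $\beta$, and the remaining part. Give the momenta a large fixed weight in the norm, and start from a late fixed time. While $\gamma'$ is in $\mathscr V$, the linearization is then close to block diagonal. Its rates are at least $10a$ on the fast part and at most $a$ on the rest. The cone $|\text{fast}|\le10|\text{rest}|$ is thus backward invariant, and growth inside it has rate at most $2a$.

By Step 1, the remaining part reaches size $r/2$ before $\gamma'$ leaves $\mathscr V$. At that moment the difference lies in the cone. Until then, therefore, $|\gamma'(t)-\gamma(t)|\le Ch^{1/4}e^{2at}$. It follows that $\gamma'(t)\in\mathcal D(\gamma(t))$ at time $t=|\ln h|/(9a)$. The second part of Proposition 5 gives
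$$\liminf_{h\to0}\kappa_h\ge\frac{\lambda_i}{9a}-6. \tag{6.4}$$

**Conclusion.** By (6.3) with $i=1$, we have $\limsup\kappa_h\le30$ on a dense subset of $\mathscr O$. By (6.4) with $i=2$, we have $\liminf\kappa_h\ge44$ on another dense subset. For fixed $h$, $\kappa_h$ is continuous in $b$. Hence, for every $j\geq1$, the sets
$$\{b:\ \kappa_h(b)<35\text{ for some }h<1/j\}\quad\text{and}\quad\{b:\ \kappa_h(b)>40\text{ for some }h<1/j\}$$
are open and dense in $\mathscr O$. Their intersection over all $j$ is residual. On it, $\liminf\kappa_h\le35$ and $\limsup\kappa_h\ge40$. ∎
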